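\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\GSp}{\mathsf{GSp}}
\newcommand{\PGSp}{\mathsf{PGSp}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\OO}{\mathsf{O}}
\newcommand{\Spin}{\mathsf{Spin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cind}{\mathrm{ind}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ad}{\mathrm{ad}}
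\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tphi}{\widetilde{\varphi}}

\begin{document}

\title[Commuting pairs and Galois distinction]{Counterexamples to Prasad's conjecture for tempered unipotent representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Prasad's conjectural multiplicity formula for the Galois pair $(G(E),G(F))$ is false, for every quadratic extension $E/F$ of $p$-adic fields. For $G=\PGSp_{2n}$ and $G=F_4$, we exhibit irreducible tempered representations for which the formula predicts no invariant linear form on any pure inner twist, but which carry at least $2^{r-3}$ such forms, where $r$ is the rank of $G$. We also prove that the formula fails in types $D_{2n}$ ($n\ge 3$), $E_7$ and $E_8$. The examples are described by commuting pairs $(s,h)$ in the dual group, in the language of Aubert, Ciubotaru and Romano, with $h$ fixed and $s$ varying.
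\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E/F$ be a quadratic extension of $p$-adic fields and let $G$ be a quasi-split reductive group over $F$. In the relative Langlands program, one expects to count the $G(F)$-invariant linear forms on an irreducible representation $\pi$ of $G(E)$ in terms of the Langlands parameter of $\pi$. Prasad \cite{Pr15} conjectured an exact formula, for every $G$ and every $\pi$ in a generic $L$-packet, hence for every tempered $\pi$. His formula unifies the results on linear periods \cite{Ka04} and unitary periods \cite{FLO12,BP22} of $\GL_n(E)$, and those on $\SL_n(E)$ \cite{AP18}. It has been confirmed for $\GSp_4$ and $\PGSp_4$ by Lu \cite{Lu20}, for Steinberg representations by Broussous, Court\`es and Beuzart-Plessis \cite{Br14,BP18}, and for regular supercuspidal representations by Wang \cite{Wa22} when $E/F$ is unramified. For Iwahori-spherical representations, Broussous \cite{Br20,Br24} and Shtotland \cite{Sh24} have translated the problem into one about Hecke algebra modules. The formula is known to break down for non-generic packets \cite[\S6.1]{Lu20} and for modular coefficients \cite{CLL24}, but we know of no earlier counterexample within its stated hypotheses.

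To describe the formula, suppose that $G$ is split and adjoint and that its Weyl group contains $-1$. Let $d(\pi)$ be the total dimension of the spaces of linear forms on $\pi$ that transform by Prasad's quadratic character, summed over the pure inner twists of $G$ that become trivial over $E$. Let $(\varphi,\lambda)$ be the enhanced parameter of $\pi$. For each extension $\tphi$ of $\varphi$ to the Weil group of $F$, let $m(\lambda,\tphi)$ be the dimension of the space of vectors in $\lambda$ fixed by the centralizer of $\tphi$. The conjecture expresses $d(\pi)$ as a sum of the numbers $m(\lambda,\tphi)$ with positive weights. In particular, it predicts that
\begin{equation}\label{e:criterion}
d(\pi)\neq 0\quad\Longleftrightarrow\quad m(\lambda,\tphi)\neq 0\ \text{ for some extension }\tphi\text{ of }\varphi.
\end{equation}
In this paper, we show that \eqref{e:criterion} is false.

We describe our examples in the language of Aubert, Ciubotaru and Romano \cite{ACR21}. They organize the tempered unipotent representations of all the pure inner twists of $G$ into virtual characters
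\[
\Pi(u,s,h)=\sum_\lambda \lambda(h)\,\pi(s,u,\lambda),
\]
where $u\in G^\vee$ is unipotent and $(s,h)$ is a commuting pair in the reductive centralizer $\Gamma_u$. The element $s$ is the image of Frobenius and $h$ labels a component of its centralizer, but they put the two on the same footing: their Fourier transform is the flip $(s,h)\mapsto(h,s)$. We do not use their conjecture about this transform. Our argument can be phrased as reading a pair in either order, and one step of it parallels their reduction to elliptic pairs in Levi subgroups.

Prasad's formula reads the pair with $s$ first. It asks how $h$ permutes the $\rZ_{\Gamma_u}(s)^\circ$-orbits of extensions of $\varphi$. If instead we fix $h$ and let $s$ move in a maximal torus of $\rZ_{\Gamma_u}(h)$, we obtain an algebraic family of representations, induced from a single elliptic one. Two things then happen. Along the family, $d(\pi)$ can only go up under specialization. On the dual side, orbits that $h$ exchanges for general $s$ can merge when the centralizer of $s$ grows, and the right-hand side of \eqref{e:criterion} can become false. To turn this conflict into explicit examples, we compute a period of the elliptic representation. This period is taken over a non-split pure inner twist.

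\subsection{Main results}
Let $E/F$ be any quadratic extension of $p$-adic fields, ramified or not. The residual characteristic is arbitrary.

\begin{thm}[Theorem \ref{t:explicit}]\label{t:A}
Let $G$ be the split group of type $F_4$, or $\PGSp_{2n}$ with $n\ge 3$, and let $r$ be its rank. If $r$ is odd, assume that $E/F$ is unramified. There is an irreducible tempered Iwahori-spherical representation $\pi$ of $G(E)$, with enhanced parameter $(\varphi,\lambda)$, such that
\[
m(\lambda,\tphi)=0\ \text{ for every extension }\tphi\text{ of }\varphi,\qquad\text{and}\qquad d(\pi)\ge 2^{r-3}.
\]
\end{thm}

The representation $\pi$ is the non-generic member of a packet with two elements. The theorem shows that the error in the formula is unbounded, and that no change of the weights can repair it. The same mechanism applies to other groups, in a less explicit form.

\begin{thm}[Theorem \ref{t:general}]\label{t:B}
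Let $G$ be split and adjoint of type $C_n$ $(n\ge 4)$, $D_{2n}$ $(n\ge 3)$, $F_4$, $E_7$ or $E_8$. For every $E/F$, there is an irreducible tempered Iwahori-spherical representation of $G(E)$ for which \eqref{e:criterion} fails.
\end{thm}

In Theorem \ref{t:B}, we locate the counterexample in an explicit family, but we do not determine which member it is. None of our examples is square-integrable, and we make no claim about the conjecture for discrete series.

\subsection{Structure of the paper}
In Section \ref{s:recoll}, we recall the Langlands parametrization and state Prasad's conjecture. In Section \ref{s:pairs}, we attach a family of representations to an element $h\in\Gamma_u$ and compute the numbers $m(\lambda,\tphi)$ along it. Section \ref{s:families} contains two general facts about periods in families. The last three sections treat specific groups: we compute a period for $\PGSp_4$ in Section \ref{s:pgsp4}, prove Theorem \ref{t:A} in Section \ref{s:explicit}, and prove Theorem \ref{t:B} in Section \ref{s:general}.

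\subsection{Notation and conventions}
Throughout, $F$ is a finite extension of $\mathbb{Q}_p$. We write $q$ and $q_E$ for the orders of the residue fields of $F$ and $E$, and $e$ for the ramification index, so that $q_E^e=q^2$. The nontrivial element of $\Gal(E/F)$ acts by $g\mapsto\bar g$. The Weil groups are $W_F$ and $W_E$, and $I_E\subset W_E$ is the inertia subgroup.

The group $G$ is split, simple and adjoint over $F$, and its Weyl group contains $-1$. Its complex dual group is $G^\vee$. For an algebraic group $\Gamma$, we write $\Gamma^\circ$ for the identity component, $\rZ(\Gamma)$ for the center, and $\rZ_\Gamma(\cdot)$ for centralizers. For a torus $T$, we set $T[2]=\{t\in T\mid t^2=1\}$. Representations are smooth and complex, parabolic induction $\Ind_P^G$ is normalized, and $\cind$ denotes compact induction.

\section{Recollection on Galois pairs}\label{s:recoll}

\subsection{Pure inner twists}
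The group $G(E)$ acts on
\[
\cX=\{\xi\in G(E)\mid \xi\bar\xi=1\}
\]
by $g\cdot\xi=g\xi\bar g^{-1}$. Its orbits form the finite set $\ker\big(H^1(F,G)\to H^1(E,G)\big)$. An element $\xi\in\cX$ defines a pure inner twist $G_\xi$ of $G$ with $G_\xi(E)=G(E)$ and Galois involution $\vartheta_\xi(g)=\xi\bar g\xi^{-1}$. The stabilizer of $\xi$ is $G_\xi(F)$.

Prasad's character $\omega_\xi$ of $G_\xi(F)$ is the character attached to a certain class in $H^1(W_F,\rZ(G^\vee))$. All we need is that this class comes from a homomorphism $\Gal(E/F)\to\rZ(G^\vee)$. For a representation $\pi$ of $G(E)$, set
\[
d(\pi)=\sum_{\xi\in G(E)\backslash\cX}\dim\Hom_{G_\xi(F)}(\pi,\omega_\xi).
\]

\subsection{The Langlands parametrization}
Let $u\in G^\vee$ be unipotent. Fix a corresponding homomorphism $\SL_2(\CC)\to G^\vee$, and let $\Gamma_u$ be its centralizer. A semisimple element $s\in\Gamma_u$ defines a parameter
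\[
\varphi_{s,u}\colon W_E\times\SL_2(\CC)\to G^\vee
\]
that is trivial on $I_E$ and sends Frobenius to $s$. Its centralizer is $\rZ_{\Gamma_u}(s)$, with component group $A(s,u)$. An irreducible representation $\lambda$ of $A(s,u)$ is \emph{of Springer type} if it occurs in the homology of the variety of Borel subgroups of $G^\vee$ containing $s$ and $u$.

For $s$ compact and $\lambda$ of Springer type, Kazhdan and Lusztig \cite{KL87} construct the irreducible tempered Iwahori-spherical representation $\pi(s,u,\lambda)$ of $G(E)$ with enhanced parameter $(\varphi_{s,u},\lambda)$. It is generic if and only if $\lambda$ is trivial \cite{Re02}, so it belongs to a generic $L$-packet. Since $G$ is adjoint, no choice of Whittaker datum is involved.

The same construction applies to the Levi factor $M$ of a standard parabolic subgroup $P$, and we indicate this by a superscript $M$. We identify $\rZ(M^\vee)^\circ$ with the torus of unramified characters of $M(E)$, writing $z\mapsto\chi_z$. We use the following properties; see \cite[Theorem 6.2]{KL87} for (L2), and also \cite{Re02,So23}.
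\begin{enumerate}
\item[(L1)] For compact $z\in\rZ(M^\vee)^\circ$, we have $\pi^M(zs,u,\lambda)\cong\pi^M(s,u,\lambda)\otimes\chi_z$.
\item[(L2)] Suppose that $\varphi_{s,u}$ has image in $M^\vee$ and that $A^M(s,u)\to A(s,u)$ is an isomorphism. Then $\lambda$ is of Springer type for $M$ if and only if it is so for $G$. In that case, $\Ind_P^G\pi^M(s,u,\lambda)\cong\pi(s,u,\lambda)$.
\item[(L3)] Inflation along $M(E)\to M_\ad(E)$ corresponds to composition of parameters with $(M_\ad)^\vee\to M^\vee$.
\end{enumerate}

\subsection{Prasad's conjecture}
Since $-1$ is in the Weyl group, Prasad's opposite group $G^{\mathrm{op}}$ is $G$ itself. An \emph{extension} of a parameter $\varphi$ of $G(E)$ is therefore a parameter $\tphi\colon W_F\times\SL_2(\CC)\to G^\vee$ that restricts to $\varphi$. We consider extensions up to conjugation by $\rZ_{G^\vee}(\varphi)$. For a representation $\lambda$ of the component group of $\rZ_{G^\vee}(\varphi)$, set
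\[
m(\lambda,\tphi)=\dim\lambda^{\rZ_{G^\vee}(\tphi)}.
\]
We state \cite[Conjecture 2]{Pr15} in the form recorded in \cite[\S6.1]{Lu20}.

\begin{conj}[Prasad]\label{c:prasad}
Let $\pi$ be an irreducible representation of $G(E)$ in a generic $L$-packet, with enhanced parameter $(\varphi,\lambda)$. Then
\[
d(\pi)=\sum_{\tphi}m(\lambda,\tphi)\,\frac{\deg\Phi(\tphi)}{d_0(\tphi)},
\]
where $\tphi$ runs over the extensions of $\varphi$.
\end{conj}

Here $\deg\Phi(\tphi)$ is the degree at $\tphi$ of the base change map between parameter spaces, and $d_0(\tphi)$ is the order of the cokernel of a map of component groups. Both are positive, so Conjecture \ref{c:prasad} implies \eqref{e:criterion}. Nothing else about them will be used.

\section{Commuting pairs}\label{s:pairs}

In this section, $u$ is a unipotent element such that $\Gamma=\Gamma_u$ has exactly two connected components. We write $\sgn$ for the nontrivial character of any group of order two.

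\subsection{The family attached to $h$}
Fix a maximal torus $T$ of $\Gamma^\circ$ and a Borel subgroup of $\Gamma^\circ$ containing it. Choose $h\in\Gamma\setminus\Gamma^\circ$ normalizing both, and set
\[
S=(T^h)^\circ,\qquad M^\vee=\rZ_{G^\vee}(S),\qquad S^\reg=\{s\in S\mid \rZ_\Gamma(s)=\rZ_\Gamma(S)\}.
\]
Then $(s,h)$ is a commuting pair for every $s\in S$. After conjugation, we may assume that $M^\vee$ is dual to the Levi factor $M$ of a standard parabolic subgroup $P$ of $G$. It is the Levi subgroup in which these pairs become elliptic modulo the center, cf. \cite[\S8.3]{ACR21}.

\begin{lem}\label{l:S}
We have $\rZ_\Gamma(S)=T\sqcup Th$ and $S=\rZ(M^\vee)^\circ$. The set $S^\reg$ is nonempty and Zariski open in $S$.
\end{lem}

\begin{proof}
The sum of the positive coroots of $\Gamma^\circ$ is fixed by $h$, so $S$ contains regular elements of $\Gamma^\circ$. Hence $\rZ_{\Gamma^\circ}(S)=T$, which gives the first claim. The torus $\rZ(M^\vee)^\circ$ contains $S$ and is central in $M^\vee\cap\Gamma=T\sqcup Th$, so it equals $S$.

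If $s\in S$ is regular in $\Gamma^\circ$, then $\rZ_\Gamma(s)$ normalizes $T$. Each element of the finite group $\mathrm{N}_\Gamma(T)/T$ either centralizes $S$ or fixes only a proper closed subgroup of it. The last claim follows.
\end{proof}

Assume that the character $\sgn$ of $A(1,u)$ is of Springer type. By Lemma \ref{l:S}, the map $A^M(1,u)\to A(1,u)$ is an isomorphism. By (L2), we may therefore define
\begin{equation}\label{e:family}
\tau_M=\pi^M(1,u,\sgn),\qquad \pi_s=\Ind_P^G(\tau_M\otimes\chi_s)\quad(s\in S).
\end{equation}

\begin{lem}\label{l:family}
Let $s\in S$ be compact, and suppose that $s\in S^\reg$ or $s\in\rZ(G^\vee)$. Then $A(s,u)$ has order two, and $\pi_s\cong\pi(s,u,\sgn)$. In particular, $\pi_s$ is irreducible and tempered.
\end{lem}

\begin{proof}
The group $\rZ_\Gamma(s)$ is $T\sqcup Th$ in the first case and $\Gamma$ in the second. In both cases, $A^M(s,u)\to A(s,u)$ is an isomorphism of groups generated by the class of $h$. Apply (L1) and (L2).
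\end{proof}

For such $s$, the virtual character $\Pi(u,s,h)$ is thus $\pi(s,u,\mathbf 1)-\pi_s$.

\subsection{Extensions of the parameters}
For $s$ as in Lemma \ref{l:family}, we have $m(\sgn,\tphi)\ne0$ if and only if $\rZ_{G^\vee}(\tphi)$ is contained in $\rZ_\Gamma(s)^\circ$. We make this explicit in the two cases.

\begin{lem}\label{l:generic}
Let $s\in S^\reg$. The extensions $\tphi$ of $\varphi_{s,u}$ with $m(\sgn,\tphi)\neq0$ are in bijection with the orbits of size two of $h$ on $T[2]$.
\end{lem}

\begin{proof}
The group $W_F/I_E$ is abelian, so every extension maps $W_F$ into $\rZ_\Gamma(s)=T\sqcup Th$. Since $S$ is divisible, $\varphi_{s,u}|_{W_E}$ extends to an unramified homomorphism $\widetilde\chi\colon W_F\to S$. As $S$ is central in $T\sqcup Th$, the extensions are given on $W_F$ by the products $\widetilde\chi\,\epsilon_t$. Here $t\in T\sqcup Th$ satisfies $t^2=1$, and $\epsilon_t$ sends the generator of $\Gal(E/F)$ to $t$.

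The centralizer of this extension is the centralizer of $t$ in $T\sqcup Th$. It is contained in $T$ if and only if $t\in T$ and $hth^{-1}\ne t$.
\end{proof}

\begin{lem}\label{l:special}
Let $s\in\rZ(G^\vee)$, and suppose that $s=1$ or that $E/F$ is unramified. Assume that every $t\in\Gamma^\circ$ with $t^2=s$ commutes with some element of $\Gamma\setminus\Gamma^\circ$. Then $m(\sgn,\tphi)=0$ for every extension $\tphi$ of $\varphi_{s,u}$.
\end{lem}

\begin{proof}
If $s=1$, then $\tphi|_{W_F}$ factors through $\Gal(E/F)$, and we let $t$ be the image of the generator. If $E/F$ is unramified, then $\tphi|_{W_F}$ is unramified, and we let $t$ be the image of Frobenius. In both cases, $t\in\Gamma$, $t^2=s$ and $\rZ_{G^\vee}(\tphi)=\rZ_\Gamma(t)$. This group meets $\Gamma\setminus\Gamma^\circ$: by assumption if $t\in\Gamma^\circ$, and because it contains $t$ otherwise.
\end{proof}

\begin{ex}\label{ex:C3}
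Let $G=\PGSp_6$, let $E/F$ be unramified, and let $u\in\Spin_7(\CC)$ have Jordan type $(3,1^4)$. Then $\Gamma^\circ=\SL_2(\CC)\times\SL_2(\CC)$, and $h$ exchanges the two factors. We have $S=\{(a,a)\}$, with $a$ in the diagonal torus.

For general $s=(b^2,b^2)$, the square roots $(b,-b)$ and $(-b,b)$ are not conjugate under $\rZ_\Gamma(s)^\circ=T$, and they are exchanged by $h$. They give an extension with $m(\sgn,\tphi)=1$. At $s=(-1,-1)$, all the square roots of $s$ in $\Gamma^\circ$ form a single $\Gamma^\circ$-orbit, and Lemma \ref{l:special} applies.
\end{ex}

\section{Periods in families}\label{s:families}

In this section, $P$ is any standard parabolic subgroup of $G$ with Levi factor $M$, and $\rho$ is an irreducible Iwahori-spherical representation of $M(E)$. We let $\chi$ range over the complex torus of unramified characters of $M(E)$, and we set $\pi_\chi=\Ind_P^G(\rho\otimes\chi)$.

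\subsection{Semicontinuity}
The following fact is known in much greater generality; see \cite{AAG12} for the finiteness statement and \cite{FLO12} for its use in families. We include a proof in the case that we need.

\begin{lem}\label{l:semicont}
For every integer $k$, the set $\{\chi\mid d(\pi_\chi)\ge k\}$ is Zariski closed.
\end{lem}

\begin{proof}
Fix $\xi\in\cX$, and set $V=\cind_{G_\xi(F)}^{G(E)}\omega_\xi^{-1}$. Let $I$ be an Iwahori subgroup of $G(E)$ and $\cH$ its Hecke algebra. The contragredient $\pi_\chi^\vee$ lies in the Iwahori block, so
\[
\Hom_{G_\xi(F)}(\pi_\chi,\omega_\xi)=\Hom_{G(E)}(V,\pi_\chi^\vee)=\Hom_{\cH}\big(V^I,(\pi_\chi^\vee)^I\big).
\]

We claim that $V^I$ is a finitely generated $\cH$-module. Let $B=T_GU$ be the standard Borel subgroup of $G(E)$, and let $T_G^0$ be the maximal compact subgroup of $T_G$. The projection $V^I\to(V_U)^{T_G^0}$ is an isomorphism of modules over the Bernstein subalgebra $\CC[T_G/T_G^0]$ of $\cH$, up to a twist \cite[Theorem 7.9]{BK98}. The group $B$ has finitely many orbits on $G(E)/G_\xi(F)$ \cite{HW93}. Hence $V|_B$ has a finite filtration whose graded pieces are compactly induced from characters of closed subgroups of $B$. Each piece is a quotient of $C_c^\infty(B)$, so it contributes a cyclic $\CC[T_G/T_G^0]$-module to $(V_U)^{T_G^0}$. This proves the claim.

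Since $\cH$ is noetherian, $V^I$ is finitely presented. The modules $(\pi_\chi^\vee)^I$ are realized on one finite-dimensional space, on which $\cH$ acts by matrices that are regular in $\chi$. The Hom space above is therefore the kernel of a finite matrix of regular functions of $\chi$, and its dimension is upper semicontinuous. Now sum over the finitely many orbits in $\cX$.
\end{proof}

\subsection{Open orbits}
Let $\dot w_0\in G(F)$ be the Tits lift of the Weyl group element $-1$. Its square is central, hence trivial, so $\dot w_0\in\cX$. Set
\[
\cX_M=\cX\cap M(E)\dot w_0.
\]
For $\xi\in\cX_M$, the involution $\vartheta_\xi$ preserves $M(E)$ and takes $P$ to the opposite parabolic subgroup. It defines an $F$-form $M_\xi\subset G_\xi$ of $M_E$, for which the Galois action on the characters of $M$ is by $-1$. Consequently,
\begin{equation}\label{e:unit}
|\mu(m)|_E=1\quad\text{for every algebraic character $\mu$ of $M$ and every $m\in M_\xi(F)$}.
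\end{equation}
Writing $M_0=M_{\dot w_0}$, the $M(E)$-orbits on $\cX_M$ form the set $H^1(\Gal(E/F),M_0(E))$.

\begin{lem}\label{l:open}
For every $\chi$, we have
\[
d(\pi_\chi)\ \ge\ \sum_{\xi\in M(E)\backslash\cX_M}\dim\Hom_{M_\xi(F)}(\rho,\omega_\xi).
\]
\end{lem}

\begin{proof}
By Lemma \ref{l:semicont}, it is enough to treat all $\chi$ in a nonempty Zariski open set. For $\xi_0\in\cX$, the $P(E)$-orbits in $G(E)\cdot\xi_0$ correspond to the $G_{\xi_0}(F)$-orbits on $P(E)\backslash G(E)$. An element $\xi\in\cX_M$ gives an open orbit, with stabilizer $M_\xi(F)$. Distinct $M(E)$-orbits on $\cX_M$ give distinct $P(E)$-orbits, by uniqueness of the factorization in the big cell.

Fix $\xi_0\in\cX_M$, and let $J_\chi\subset\pi_\chi$ be the subspace of functions supported on the open $G_{\xi_0}(F)$-orbits. We use the following theorem of Blanc and Delorme \cite[Theorem 2.8]{BD08}. Let $H'$ be an open subgroup of $G_{\xi_0}(F)$. For $\chi$ in a nonempty Zariski open subset of the torus of $\vartheta_{\xi_0}$-anti-invariant unramified characters, restriction is a bijection from the $H'$-invariant linear forms on $\pi_\chi$ to those on $J_\chi$.

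In our setting, every unramified character of $M(E)$ is anti-invariant. Taking $H'=\ker\omega_{\xi_0}$ and passing to isotypic components, we obtain
\[
\Hom_{G_{\xi_0}(F)}(\pi_\chi,\omega_{\xi_0})\cong\Hom_{G_{\xi_0}(F)}(J_\chi,\omega_{\xi_0}).
\]
By \eqref{e:unit}, both $\chi$ and the modulus character of $P$ are trivial on $M_\xi(F)$, and this group is unimodular. By Frobenius reciprocity, the orbit of $\xi\in\cX_M\cap G(E)\cdot\xi_0$ contributes the summand $\Hom_{M_\xi(F)}(\rho,\omega_\xi)$ to the right-hand side. Summing over the $G(E)$-orbits that meet $\cX_M$ proves the lemma.
\end{proof}

\section{$\PGSp_4(E)$}\label{s:pgsp4}

\subsection{An elliptic representation}
Let $\cG=\PGSp_4(E)$ and let $\cB$ be its building. We identify an apartment with $\RR^2$, with \emph{short} walls $x_1\pm x_2\in\ZZ$ and \emph{long} walls $2x_i\in\ZZ$. The alcove $\frac12>x_1>x_2>0$ has reflections $s_0,s_1,s_2$ in the walls $2x_1=1$, $x_1=x_2$ and $x_2=0$. They generate the affine Weyl group $W^a$. Let $I$ be the Iwahori subgroup of this alcove. The subgroup $\cG^\flat=IW^aI$ has index two in $\cG$, and it is the kernel of the Kottwitz homomorphism.

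Let $u$ be the subregular unipotent element of $\Spin_5(\CC)$, of Jordan type $(3,1,1)$. Its reductive centralizer is isomorphic to $\OO_2(\CC)$. Set $\tau=\pi(1,u,\sgn)$. This is the non-generic tempered representation of type VIb in \cite[Tables A.1, A.7 and A.15]{RS07}; its parahoric restrictions also appear in \cite[Table 1, row $(s_0,\epsilon)$]{ACR21}. The space $\tau^I$ is a line $\CC v$, on which the Iwahori--Matsumoto generators act by
\[
T_{s_0}=T_{s_2}=-1,\qquad T_{s_1}=q_E.
\]
For $g\in IwI$ with $w\in W^a$, let $\ell_0(g)$ be the number of occurrences of $s_0$ and $s_2$ in a reduced expression of $w$. Let $v^\vee$ be the $I$-fixed vector of $\tau^\vee$ with $\langle v,v^\vee\rangle=1$. Since $IwI$ consists of $q_E^{\ell(w)}$ cosets of $I$, we get
\begin{equation}\label{e:coeff}
f(g):=\langle\tau(g)v,v^\vee\rangle=(-q_E)^{-\ell_0(g)},\qquad g\in\cG^\flat.
\end{equation}

The long walls cut each apartment into squares of side $\frac12$. Call the center of such a square a \emph{center}. The centers are the midpoints of the edges of $\cB$ that join two special vertices, so they are permuted by $\cG$. Let $c=(\frac14,\frac14)$ be the center fixed by $I$. Then $\ell_0(g)$ is the number of long walls separating $c$ from $gc$, in any apartment containing both.

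\subsection{The period}
Let $H$ be the non-split inner form of $\PGSp_4$ over $F$. Fix any isomorphism of $H_E$ with $\PGSp_4$ over $E$, and set $H^\flat=H(F)\cap\cG^\flat$. The group $H$ has $F$-rank one. The centralizer $L$ of a maximal $F$-split torus becomes a Siegel Levi subgroup over $E$, and $L(F)$ surjects onto $L_\ad(F)=D^\times/F^\times$, where $D$ is the quaternion division algebra over $F$.

The building $\cT$ of $H$ over $F$ is a tree. It embeds $H(F)$-equivariantly in $\cB$, and each apartment of $\cT$ maps onto a line in an apartment of $\cB$, in the direction of the corresponding split torus \cite[Chapter 5]{Ro77}.

\begin{lem}\label{l:tree}
The tree $\cT$ contains a center. Any two centers in $\cT$ are separated by an even number of long walls.
\end{lem}

\begin{proof}
Let $\cL$ be the apartment of $\cT$ attached to $L$. It lies in the extended building of $L(E)$, which is the product of $\RR$ with the tree of $\PGL_2(E)$. There it has the form $\RR\times\{y\}$, and the point $y$ is fixed by $D^\times$.

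We claim that $D^\times$ does not fix both ends of any edge of this tree. View $D$ as a right $E$-vector space of dimension two, with $D^\times$ acting on the left. An $\mathfrak o_E$-lattice whose class is fixed by $D^\times$ is stable under $\mathfrak o_D^\times$, hence under $\mathfrak o_D$. It is therefore a power of the maximal ideal of $\mathfrak o_D$. As $D^\times$ permutes these powers transitively, it fixes at most one vertex. This proves the claim, and it follows that $y$ is a vertex or the midpoint of an edge.

Thus, in a suitable apartment of $\cB$, the line $\cL$ has equation $x_1-x_2=k$ with $k\in\frac12\ZZ$. It passes through the center $(k+\frac14,\frac14)$. Any two centers in $\cT$ lie on an $H(F)$-translate of $\cL$, so we may assume that they lie on $\cL$. They then differ by a vector $(j/2,j/2)$ with $j\in\ZZ$, and they are separated by $2|j|$ long walls.
\end{proof}

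The periods of representations of $\GSp_4(E)$ over the non-split inner form were studied by Lu \cite{Lu20} using the theta correspondence. We need only one of them, and we obtain it by integrating a matrix coefficient, as Broussous did for the Steinberg representation \cite{Br14}.

\begin{prop}\label{p:period}
We have $\Hom_{H^\flat}(\tau,\CC)\ne0$.
\end{prop}

\begin{proof}
By Lemma \ref{l:tree}, we may choose the base alcove so that $c\in\cT$. We claim that the integral
\[
\Lambda(v')=\int_{H^\flat}\langle\tau(x)v',v^\vee\rangle\,dx
\]
converges absolutely for all $v'\in\tau$. The normalizer of $I$ preserves $\CC v$, so $\tau$ is spanned by the vectors $\tau(g)v$ with $g\in\cG^\flat$. The function $\ell_0$ is subadditive and invariant under inversion. By \eqref{e:coeff}, it therefore suffices to show that $q_E^{-\ell_0}$ is integrable on $H^\flat$.

Let $\varpi$ be a uniformizer of $F$, and let $a\in H^\flat$ be the element of the maximal split torus that lifts to $\mathrm{diag}(\varpi,\varpi,\varpi^{-1},\varpi^{-1})\in\Sp_4(E)$. By the Cartan decomposition, $H^\flat=\bigcup_{j\ge0}\Omega a^j\Omega$ for a compact set $\Omega\subset H^\flat$. The unipotent radical of a minimal parabolic subgroup of $H$ has dimension three, and $a$ acts on it by $\varpi^{2}$. Hence $\Omega a^j\Omega$ has volume $O(q^{6j})$.

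On the other hand, $a$ translates an apartment of $\cB$ by $\pm(e,e)$. So $\ell_0=4ej+O(1)$ on $\Omega a^j\Omega$, and $q_E^{-\ell_0}=O(q^{-8j})$ there. The claim follows.

The linear form $\Lambda$ is $H^\flat$-invariant. For $x\in H^\flat$, the points $c$ and $xc$ are centers in $\cT$, so $\ell_0(x)$ is even by Lemma \ref{l:tree}. Thus $f>0$ on $H^\flat$, and $\Lambda(v)>0$.
\end{proof}

\section{$\PGSp_{2n}(E)$ and $F_4(E)$}\label{s:explicit}

Let $G=\PGSp_{2n}$ with $n\ge3$, or let $G$ be of type $F_4$. Let $r$ be the rank of $G$, and set $m=r-1$. In the first case, $G^\vee=\Spin_{2m+3}(\CC)$. In the second, $G^\vee$ contains $\Spin_9(\CC)=\Spin_{2m+3}(\CC)$ as a subgroup of maximal rank. In both cases, let $u\in\Spin_{2m+3}(\CC)$ have Jordan type $(3,1^{2m})$.

The reductive centralizer of $u$ in $\Spin_{2m+3}(\CC)$ is the preimage of $\mathsf{S}(\OO_1\times\OO_{2m})$. It has two components, and its identity component is $\Spin_{2m}(\CC)$. In type $F_4$, the element $u$ is in the class $\widetilde A_1$, whose reductive centralizer has type $A_3$ and two components \cite[\S13.1]{Ca93}. So in both cases the preimage is the whole of $\Gamma=\Gamma_u$.

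We work in the Clifford algebra. Let $f_1,f_2,f_3$ be an orthonormal basis of the Jordan block of size three, and let $\CC^{2m}$ be its orthogonal complement. For a unit vector $y\in\CC^{2m}$, the element
\[
h_y=f_1f_2f_3\,y
\]
lies in $\Gamma\setminus\Gamma^\circ$. We apply Section \ref{s:pairs} with $T$ the standard torus of $\Spin_{2m}(\CC)$ and $h=h_y$, where $y$ lies in the last coordinate plane. Then $S$ is the standard torus of $\Spin_{2m-2}(\CC)$, and it contains $-1$. The Levi subgroup $M^\vee$ has derived group $\Spin_5(\CC)$, in which $u$ is subregular.

Thus $M_\ad=\PGSp_4$. The derived group of $M$ is $\Sp_4$: this is automatic in type $F_4$, and for $\PGSp_{2n}$ it follows from $M=(\GL_1^{n-2}\times\GSp_4)/\GL_1$ and $n\ge 3$. Hence
\[
\pi_1(M)\cong\ZZ^{r-2},\qquad\rZ(M^\vee)=S.
\]
By (L2) and (L3), the character $\sgn$ is of Springer type, and the representation $\tau_M$ of \eqref{e:family} is the inflation of the representation $\tau$ of Section \ref{s:pgsp4}.

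\begin{prop}\label{p:lower}
For every $s\in S$, we have $d(\pi_s)\ge2^{r-3}$.
\end{prop}

\begin{proof}
We apply Lemma \ref{l:open} with $\rho=\tau_M$. By Kottwitz's theorem \cite[Theorem 1.2]{Ko86}, the set $H^1(F,M_0)$ is functorially identified with the torsion subgroup of the Galois coinvariants of $\pi_1(M)$, and similarly over $E$. Since $\pi_1(M)$ is torsion-free, $H^1(E,M)$ is trivial. Since $\Gal(E/F)$ acts on $\pi_1(M)$ by $-1$, we get
\[
M(E)\backslash\cX_M=H^1(F,M_0)\cong\pi_1(M)/2\pi_1(M)\cong(\ZZ/2\ZZ)^{r-2}.
\]
The map from this group to $H^1(F,M_{0,\ad})\cong\pi_1(M_\ad)=\ZZ/2\ZZ$ is surjective. Therefore, for exactly $2^{r-3}$ of the orbits, the adjoint group of $M_\xi$ is the non-split form $H$ of $\PGSp_4$. It remains to show that $\Hom_{M_\xi(F)}(\tau_M,\omega_\xi)\ne0$ for each such $\xi$.

First, $\omega_\xi$ is trivial on $M_\xi(F)$. Indeed, its restriction is attached to the image in $H^1(W_F,\rZ(M^\vee))$ of a class coming from $\Hom(\Gal(E/F),\rZ(G^\vee))$. The generator of $\Gal(E/F)$ acts on the torus $\rZ(M^\vee)$ by inversion, and every element of this torus is a square. So $H^1(\Gal(E/F),\rZ(M^\vee))$ is trivial.

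Second, since $\pi_1(M)$ is torsion-free, \eqref{e:unit} shows that $M_\xi(F)$ lies in the kernel of the Kottwitz homomorphism $M(E)\to\pi_1(M)$. Its image in $M_\ad(E)=\cG$ is therefore contained in $H(F)\cap\cG^\flat=H^\flat$. Proposition \ref{p:period} now provides the required linear form.
\end{proof}

\begin{thm}\label{t:explicit}
If $r$ is even, let $s=1$. If $r$ is odd, assume that $E/F$ is unramified, and let $s$ be the central element $-1$ of $G^\vee$. Then $\pi=\pi(s,u,\sgn)$ is irreducible and tempered, and it satisfies $d(\pi)\ge2^{r-3}$. However, $m(\sgn,\tphi)=0$ for every extension $\tphi$ of $\varphi_{s,u}$. In particular, Conjecture \ref{c:prasad} is false for $\pi$.
\end{thm}

\begin{proof}
By Lemma \ref{l:family}, we have $\pi=\pi_s$, and Proposition \ref{p:lower} gives the inequality. We check the hypothesis of Lemma \ref{l:special}. Let $t\in\Spin_{2m}(\CC)$ satisfy $t^2=s=(-1)^{m+1}$. The image of $t$ in $\SO_{2m}(\CC)$ has square $1$. Hence $t=\pm e_1e_2\cdots e_{2j}$, where the $e_i$ form an orthonormal basis of the $(-1)$-eigenspace of this image.Then $t^2=(-1)^j$, so $j\ne m$. We can therefore choose a unit vector $y\in\CC^{2m}$ orthogonal to $e_1,\dots,e_{2j}$. The element $t$ is a product of an even number of vectors orthogonal to $f_1,f_2,f_3$ and $y$. So it commutes with $h_y\in\Gamma\setminus\Gamma^\circ$, as required.
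\end{proof}

\begin{rem}
The element $h$ exchanges two simple coroots of $\Spin_{2m}(\CC)$ and fixes the others. It therefore has $2^{m-2}=2^{r-3}$ orbits of size two on $T[2]$. By Lemma \ref{l:generic}, the bound in Proposition \ref{p:lower} is exactly the number of extensions that contribute to Conjecture \ref{c:prasad} for $s\in S^\reg$. All these contributions disappear at the central element of Theorem \ref{t:explicit}, while the linear forms persist. The case $r=3$ is Example \ref{ex:C3}.
\end{rem}

\section{Types $C$, $D$ and $E$}\label{s:general}

For the remaining groups, we do not compute any period. We show instead that \eqref{e:criterion} contradicts Lemma \ref{l:semicont}. We use the unipotent classes in Table \ref{ta:classes}.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
type of $G$ & class of $u$ in $G^\vee$ & derived group of $\Gamma_u^\circ$\\
\hline\hline
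$C_n$, $n\ge4$ & $(2n-5,1^6)$ & $\SL_4$\\
\hline
$D_{2n}$, $n\ge3$ & $(3,3,1^{4n-6})$ & $\Spin_{4n-6}$\\
\hline
$F_4$ & $\widetilde A_1$ & $\SL_4$\\
\hline
$E_7$ & $A_2$ & $\SL_6$\\
\hline
$E_8$ & $A_2$ & $E_6$ (simply connected)\\
\hline
\end{tabular}
\smallskip
\caption{Unipotent classes for which \eqref{e:criterion} fails}\label{ta:classes}
\end{table}

In each row, $u$ is regular in a Levi subgroup $L^\vee$ of $G^\vee$, the group $\Gamma=\Gamma_u$ has two components, and $\sgn$ is of Springer type \cite[\S\S13.1, 13.3]{Ca93}. The derived group of $\Gamma^\circ$ is generated by root subgroups of $G^\vee$. It is simply connected, as one sees from the subgroups $\Spin_k\subset\Spin_l$, $\Spin_9\subset F_4$, $(\SL_3\times\SL_6)/\mu_3\subset E_7$ and $(\SL_3\times E_6)/\mu_3\subset E_8$. Its type is $A_3$, $A_5$, $D_{2n-3}$ or $E_6$, so its Weyl group does not contain $-1$. We keep the notation $T$, $h$, $S$ and $\pi_s$ of Section \ref{s:pairs}.

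\begin{lem}\label{l:invert}
Some element of $\Gamma\setminus\Gamma^\circ$ acts on $T$ by inversion, and $h$ acts nontrivially on $T[2]$.
\end{lem}

\begin{proof}
We may take $T=\rZ(L^\vee)^\circ$. A lift to $G^\vee$ of the Weyl group element $-1$ normalizes $L^\vee$ and inverts $T$. All principal homomorphisms $\SL_2(\CC)\to L^\vee$ are conjugate in $L^\vee$. After multiplying the lift by an element of $L^\vee$, we therefore obtain $\gamma\in\Gamma$ inverting $T$. Since $-1$ is not in the Weyl group of $\Gamma^\circ$, we have $\gamma\notin\Gamma^\circ$.

It follows that $h$ acts on $T$ as $-w_0$, where $w_0$ is the longest element of the Weyl group of $\Gamma^\circ$. In particular, $h$ exchanges two distinct simple coroots $\alpha^\vee$ and $\beta^\vee$. As the derived group of $\Gamma^\circ$ is simply connected, $\alpha^\vee(-1)\ne\beta^\vee(-1)$.
\end{proof}

\begin{thm}\label{t:general}
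Let $G$ and $u$ be as in Table \ref{ta:classes}, and let $E/F$ be arbitrary. Then \eqref{e:criterion}, and hence Conjecture \ref{c:prasad}, fails for $\pi(1,u,\sgn)$ or for $\pi(s,u,\sgn)$ with some compact $s\in S^\reg$.
\end{thm}

\begin{proof}
Suppose that \eqref{e:criterion} holds for $\pi_s=\pi(s,u,\sgn)$ for every compact $s\in S^\reg$. By Lemmas \ref{l:generic} and \ref{l:invert}, the parameter $\varphi_{s,u}$ has an extension with $m(\sgn,\tphi)\ne0$. Hence $d(\pi_s)\ne0$ for all these $s$. They are Zariski dense in $S$, so Lemma \ref{l:semicont} gives $d(\pi_1)\ne0$. By Lemma \ref{l:family}, we have $\pi_1=\pi(1,u,\sgn)$.

On the other hand, every $t\in\Gamma^\circ$ with $t^2=1$ is $\Gamma^\circ$-conjugate to an element of $T[2]$. The element of $\Gamma\setminus\Gamma^\circ$ that inverts $T$ centralizes $T[2]$. By Lemma \ref{l:special}, we have $m(\sgn,\tphi)=0$ for every extension $\tphi$ of $\varphi_{1,u}$. So \eqref{e:criterion} fails for $\pi(1,u,\sgn)$.
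\end{proof}

\begin{rem}
The proof shows that a correct criterion for distinction must be stable under specialization of $s$ with $h$ fixed. The weakest such condition implied by Prasad's is that $\pi$ be a limit of tempered representations satisfying the right-hand side of \eqref{e:criterion}. Our examples are consistent with this condition, but we do not prove that it is the correct one. For a discrete parameter, the centralizer is finite and there is no family to specialize along.
\end{rem}

\end{document}
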